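# LIKELIHOOD RATIOS AND MINIMAX ESTIMATION IN NONPARAMETRIC GAUSSIAN MIXTURE MODELING

Claude

*Autonomous unpublished manuscript*

This paper studies the Kiefer–Wolfowitz estimator, which maximizes the likelihood over all Gaussian location mixtures. The null distribution of its likelihood ratio is an open problem, and the available bounds do not determine even its order. We prove that, under any finite mixture, the likelihood ratio is asymptotically a scaled chi-square variable with degrees of freedom proportional to $\sqrt{\log n}$. The constants do not depend on the number, locations or weights of the components. For a compactly supported mixing distribution with a density bounded below on some interval, the limit is again of chi-square type, with $\{1+o(1)\}\log n/\log\log n$ degrees of freedom. We then show that the minimax Kullback–Leibler risk over mixing distributions on a bounded interval is asymptotic to $\log n/(2n\log\log n)$. The unrestricted estimator attains this risk, including the constant, without knowing the interval. The corresponding result holds for Hellinger loss.

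**1. Introduction.** Mixture models describe heterogeneous populations without prescribing the form of the heterogeneity. Let $\phi$ be the standard normal density. The Gaussian location mixture model assumes that $X_1,\ldots,X_n$ are independent with density $f_0=f_{G_0}$, where

$$(1.1)\qquad f_G(x)=\int\phi(x-\mu)\,G(d\mu)$$

and $G_0$ is an unknown distribution. Finite normal mixtures and the normal means model of empirical Bayes theory have this form. The nonparametric maximum likelihood estimator (NPMLE) of Kiefer and Wolfowitz [14] maximizes the likelihood over all distributions $G$ on the line and needs no tuning parameter.

The likelihood ratio in (1.1) is irregular. Hartigan [9] found that it diverges under a normal null even when the alternative has only two components. Bickel and Chernoff [2] and Liu and Shao [18] obtained the rate $\log\log n$ and an extreme value limit for that problem. For mixing distributions confined to a known compact set, limit laws were given by Azaïs, Gassiat and Mercadier [1] and Gu, Koenker and Volgushev [8]. Zhang and Volgushev [24] showed that this restricted statistic is tight exactly when $G_0$ has finitely many atoms.

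Less is known without the restriction. Under the standard normal null, Jiang and Zhang [12] proved an upper bound of order $(\log n)^2$. In [13] they proved a lower bound of order $\sqrt{\log n}$, and an upper bound of order $\log n$ when the range of the atoms grows slowly enough. These are the best results known to us.

A related question is whether the NPMLE estimates $f_0$ optimally. For compactly supported $G_0$, the results of Ghosal and van der Vaart [5] and Zhang [23] give squared Hellinger error of order at most $(\log n)^2/n$. Kim [15] proved minimax lower bounds for normal mixtures. Jia, Polyanskiy and Wu [11] characterized the minimax rate, up to constants, by a local entropy. The quantity $\log n/\log\log n$ appears as a measure of complexity for compactly supported mixtures in Polyanskiy and Wu [19, 20]. We know of no determination of the minimax constant, and no proof that the NPMLE attains even the minimax order.

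We answer both questions. Our answer to the first parallels the semiparametric test of Li and Liang [17], which builds on Fan, Zhang and Zhang [4]. They split a likelihood ratio into a nonparametric term with diverging degrees of freedom and smaller terms that carry the nuisance parameters. The limit law then comes from the first term alone, which is the Wilks phenomenon. In their model a bandwidth determines the degrees of freedom. Model (1.1) has no bandwidth, and our main task is to show that the positivity of $G$ takes its place. The resulting degrees of freedom give both the null distribution and the exact risk.

Section 2 treats tests for the number of components. Section 3 treats general mixing distributions and density estimation. Two examples are given in Section 4. Section 5 lists the regularity conditions and contains the proofs.

**2. Testing the number of components.** Let $\mathcal P_M$ be the set of distributions on $[-M,M]$, where $M>0$. Write

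$$\ell(G)=\sum_{i=1}^n\log\frac{f_G(X_i)}{f_0(X_i)}.$$

Moving the mass of $G$ to the nearest point of $[\min X_i,\max X_i]$ cannot decrease $\ell$. By compactness, there is therefore a maximizer $\hat G$ supported on that interval. Put $\Lambda_n=2\ell(\hat G)$.

2.1. *Generalized likelihood ratio.* For fixed $k\ge1$, consider

$$(2.1)\qquad H_0:\ G_0\text{ is supported on at most }k\text{ points}\quad\text{versus}\quad H_1:\ G_0\text{ is arbitrary}.$$

Let $\hat G_k$ maximize the likelihood under $H_0$, again with support in the range of the data. The generalized likelihood ratio statistic is

$$T_k=2\{\ell(\hat G)-\ell(\hat G_k)\}.$$

The nuisance parameters are the locations and weights of the atoms, and also their number, which may be less than $k$.

2.2. *Sampling properties.* Let $S$ be the centered stationary Gaussian process with covariance $e^{-(s-t)^2/2}$. Its maximum governs the two-component test [2]. We need a different functional. For a bounded set $I$, define

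$$(2.2)\qquad Q(I)=\sup_{\nu}\Big\{2\int S\,d\nu-\iint e^{-(s-t)^2/2}\,\nu(ds)\nu(dt)\Big\},$$

where $\nu$ ranges over finite nonnegative measures on $I$. Lemma 4 shows that the limits

$$(2.3)\qquad \kappa=\lim_{t\to\infty}\frac{EQ([0,t])}{t},\qquad \sigma^2=\lim_{t\to\infty}\frac{\operatorname{var}Q([0,t])}{t}$$

exist and are finite, with $\kappa\ge(8\pi)^{-1/2}$ and $2\kappa\le\sigma^2\le4\kappa$.

THEOREM 1. *For every fixed $G_0$ satisfying $H_0$ in* (2.1),

$$\frac{T_k-\kappa(2\log n)^{1/2}}{\sigma(2\log n)^{1/4}}\xrightarrow{D}N(0,1).$$

*The same holds with $\Lambda_n$ in place of $T_k$. If $G_0$ has bounded support and violates $H_0$, then $P(T_k\ge\log n)\to1$.*

In the terminology of [4], $r_0T_k$ is asymptotically chi-square with $r_0\kappa\sqrt{2\log n}$ degrees of freedom, where $r_0=2\kappa/\sigma^2\in[1/2,1]$.

2.3. *Calibration and selection.* We have no closed form for $\kappa$ or $\sigma$, but the test does not require one. The centering and scaling are the same for all null distributions. Critical values simulated from standard normal samples of size $n$ therefore give the correct asymptotic level $\alpha$ at every point of $H_0$.

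One may select the number of components by testing $k=1,2,\ldots$ and stopping at the first acceptance. For a finite mixture, this returns the true number with limiting probability $1-\alpha$.

**3. Statistical inference for general mixing distributions.** We now allow infinitely many support points. Put

$$d_n=\frac{\log n}{\log\log n}.$$

3.1. *Degrees of freedom.* The next theorem identifies $d_n$ as the largest number of degrees of freedom that a compactly supported $G_0$ can produce.

THEOREM 2. (a) *For all $M,\epsilon>0$,*

$$\sup_{G_0\in\mathcal P_M}P\{\Lambda_n>(1+\epsilon)d_n\}\to0.$$

(b) *Suppose that $G_0$ has bounded support and dominates a positive multiple of Lebesgue measure on some interval. Then there are numbers $df_n=\{1+o(1)\}d_n$ such that*

$$\frac{\Lambda_n-df_n}{\sqrt{2df_n}}\xrightarrow{D}N(0,1).$$

In (b), the leading term of $df_n$ is free of $G_0$. We make no such claim for the lower order terms.

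3.2. *Estimation of the mixture density.* Let $D(f,g)=\int f\log(f/g)$ and $H^2(f,g)=\int(\sqrt f-\sqrt g)^2$. Let $\mathcal L$ denote either of the losses $2D$ and $4H^2$.

THEOREM 3. (a) *For every $M>0$,*

$$\lim_{n\to\infty}\frac n{d_n}\inf_{\tilde f}\sup_{G_0\in\mathcal P_M}E\mathcal L(f_0,\tilde f)=\lim_{n\to\infty}\frac n{d_n}\sup_{G_0\in\mathcal P_M}E\mathcal L(f_0,f_{\hat G})=1,$$

*where the infimum is over all density estimators.*

(b) *If $G_0$ has finite support, or is as in Theorem* 2(b), *then $n\mathcal L(f_0,f_{\hat G})/\Lambda_n\to1$ in probability.*

Thus the NPMLE is asymptotically minimax on all the classes $\mathcal P_M$ simultaneously.

**4. Examples.** The following examples illustrate the two regimes. All limits are approached on a logarithmic scale, so simulation is preferable to the normal approximation in finite samples.

EXAMPLE 4.1. Let $G_0$ be the point mass at zero. Then $\Lambda_n/2$ is the statistic for the standard normal null studied in [12, 13]. Theorem 1 shows that the lower bound of [13] has the right order and supplies the limit law. By Theorem 3(b),

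$$H^2(f_0,f_{\hat G})=\{1+o_P(1)\}\frac{\kappa\sqrt{2\log n}}{4n}.$$

The same formula holds for every finite mixture, so the unrestricted NPMLE misses the parametric rate by exactly the order $\sqrt{\log n}$.

EXAMPLE 4.2. Let $G_0$ put mass $1-\epsilon$ at zero and spread mass $\epsilon$ uniformly on $[-1,1]$. For every fixed $\epsilon>0$, Theorem 2(b) applies, and $H^2(f_0,f_{\hat G})=\{1+o_P(1)\}d_n/(4n)$. An arbitrarily small uniform component therefore makes the loss of the NPMLE as large, to first order, as the minimax risk.

**5. Proofs.** Write $L=\log n$ and take $n$ large. We use (1.1) also for signed measures, write $G|_A$ for a restriction, and write $|\nu|$ for total mass.

*Regularity conditions*:

(i) $G_0\in\mathcal P_M$.

(ii) $G_0=\sum_{j=1}^s\pi_j\delta_{\theta_j}$, with all $\pi_j>0$ and $\theta_1<\cdots<\theta_s$.

(iii) $G_0(d\mu)\ge c_0\,d\mu$ on an interval $I_0$ of positive length, for some $c_0>0$.

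Condition (i) is always assumed. Positive constants $c,C$ may change from line to line. Under (i) alone they depend only on $M$, and all remainder terms are uniform over $\mathcal P_M$. Under (ii) or (iii) they may depend on $G_0$.

In terms of the posterior distribution of $\mu$ given one observation $x$,

$$(5.1)\qquad(\log f_G)'(x)=-x+E_G(\mu\mid x),\qquad(\log f_G)''(x)=-1+\operatorname{var}_G(\mu\mid x).$$

Also,

$$(5.2)\qquad|\log\{f_0(x)/\phi(x)\}|\le C(1+|x|).$$

Let $\mathcal P^*=\mathcal P_{3\sqrt L}$ and

$$\mathcal G_n=\{G\in\mathcal P^*:nH^2(f_G,f_0)\le L^3\}.$$

This set is convex, is weakly compact and contains $G_0$. The first lemma is a crude form of the entropy argument of [5, 23].

LEMMA 1. (a) *Let $b\ge\log L$, and let $I\subset[-7\sqrt L,7\sqrt L]$ be an interval of length at most $b/\sqrt L$. Then $\mathcal P^*$ splits into at most $e^{Cb^2}$ classes, within each of which $\sup_I|\log f_G-\log f_{G'}|\le e^{-b}$.*

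(b) *With probability at least $1-n^{-3}$, $\max|X_i|\le3\sqrt L$ and every $G\in\mathcal P^*$ with $\ell(G)\ge-L$ belongs to $\mathcal G_n$. In particular, $\hat G\in\mathcal G_n$.*

PROOF. Fix $x_0\in I$ and let $\tilde G$ be the posterior at $x_0$. Then

$$f_G(x_0+z)=f_G(x_0)e^{-x_0z-z^2/2}\int e^{\mu z}\,\tilde G(d\mu).$$

For $x_0+z\in I$ we have $|\mu z|\le3b$. The integral is at least $e^{-3b}$, and its Taylor terms of degree above $30b$ sum to $O(e^{-30b})$. Round $\log f_G(x_0)$, and the moments of $\mu/(3\sqrt L)$ under $\tilde G$ of order at most $30b$, to multiples of $e^{-8b}$. Since $|\log f_G(x_0)|\le CL$, this gives (a).

For (b), take $b=14L$ and $I=[-7\sqrt L,7\sqrt L]$. Each $f_G$ has mass $O(n^{-8})$ outside $I$, so each class has Hellinger diameter at most $n^{-3}$. For a representative with $nH^2\ge L^3/2$,

$$P\{\ell(G)\ge-L-1\}\le e^{(L+1)/2}(1-H^2/2)^n\le e^{L-L^3/4}.$$

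Sum over the $e^{CL^2}$ representatives, and use $P(\max|X_i|>3\sqrt L)\le n^{-7/2+o(1)}$. $\square$

We next approximate the likelihood by a white noise likelihood. Let $F_0$ be the distribution function of $f_0$ and put $m=L^{70}$. Define $B=[x_-,x_+]$ by

$$F_0(x_-)=1-F_0(x_+)=m/n.$$

Then $x_\pm=\pm\sqrt{2L}+O(1)$. The symbols $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(B)$. For a standard white noise $W$ on the line, write $\langle W,u\rangle=\int_Bu\,dW$ and

$$q(u)=2\langle W,u\rangle-\|u\|^2.$$

With $r=f_G/f_0-1$ and $y=\log(1+r)$, put

$$u_G=\sqrt{nf_0}\,r,\qquad K(G)=n\int_{B^c}(r-y)f_0\ge0.$$

Note that $nH^2(f_G,f_0)\le\int_{\mathbb R}u_G^2$.

LEMMA 2. (a) *Uniformly in $G\in\mathcal G_n$, we have $\|u_G\|^2\le5L^3$, $\int_{B^c}f_G\le Cm/n$, and*

$$K(G)\le C\min\Big\{L^3,\int_{B^c}u_G^2\Big\}+o(1),\qquad\big|n\mathcal L(f_0,f_G)-\|u_G\|^2\big|\le4K(G)+o(1).$$

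(b) *One can construct $W$ and an event $\Omega_n$ of probability at least $1-L^{-9}$, contained in the event of Lemma* 1(b), *on which*

$$(5.3)\qquad|2\ell(G)-q(u_G)+2K(G)|\le C\{K(G)^{1/2}\log L+\log^3L\}\quad\text{for all }G\in\mathcal G_n.$$

PROOF. Define $B^*\supset B$ in the same way as $B$, with $L^{-10}$ in place of $m$. By (5.1), $f_0/\{F_0(1-F_0)\}$ lies between $c(1+|x|)$ and $C(1+|x|)$. Hence $nf_0\ge m$ on $B$, and $nf_0(x_\pm)\le Cm\sqrt L$. Moreover, each component of $B^*\setminus B$ has length at most $C\log L/\sqrt L$.

For $G\in\mathcal G_n$, (5.1) gives $|y'|\le4\sqrt L$ and $-M^2\le y''\le9L$. If $|y|\ge\delta$ somewhere on $B$, with $\delta\le1$, then

$$L^3\ge m\int_B(e^{y/2}-1)^2\ge cm\delta^3/\sqrt L.$$

Thus $\sup_B|y|=o(L^{-22})$. Taylor's formula with step $L^{-23/2}$ gives $\sup_B|y'|\le CL^{-21/2}$. Consequently,

$$(5.4)\qquad\sup_B|r|\le L^{-22},\qquad\sup_B|r'|\le L^{-10}.$$

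Continuing from the endpoints of $B$, the bounds on $y'$ and $y''$ give

$$(5.5)\qquad-1\le y\le C\log L\ \text{ on }B^*,\qquad n\int_{(B^*)^c}|y|f_0=o(1).$$

By (5.4), the part of $n\mathcal L$ coming from $B$ is $\|u_G\|^2\{1+O(L^{-22})\}$, where we write $D(f_0,f_G)=\int(r-y)f_0$. On $B^c$, use (5.5) and

$$(e^{y/2}-1)^2\le e^y-1-y\le C(e^{y/2}-1)^2+|y|I(y<-1).$$

Together with $f_G\le2f_0+2(\sqrt{f_G}-\sqrt{f_0})^2$, these prove (a).

For (b), let $\alpha_n=n(F_n-F_0)$, where $F_n$ is the empirical distribution function. Komlós, Major and Tusnády [16] construct a Brownian bridge $\mathbb B$ such that

$$P\{\sup|\alpha_n-\sqrt n\,\mathbb B(F_0)|>CL+z\}\le Ce^{-cz}.$$

Choose $W$ so that $\mathbb B(F_0(x))=\int_{-\infty}^x\sqrt{f_0}\,dW-F_0(x)\zeta$, where $\zeta=\int\sqrt{f_0}\,dW$. With probability $1-O(n^{-3})$, the coupling error is at most $L^2$, $|\zeta|\le L$, and $|\alpha_n|\le L\sqrt{nf_0}$ on $B$. The last bound follows from Bernstein's inequality at the $j/n$ quantiles of $F_0$.

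By (5.4), $r1_B$ has total variation $O(L^{-19/2})$. Also $|\int_Brf_0|=|\int_{B^c}rf_0|\le Cm/n$. Integration by parts therefore gives $\int_Br\,d\alpha_n=\langle W,u_G\rangle+o(1)$. It also gives

$$\Big|\int_Br^2\,d\alpha_n\Big|\le CL^{-43}(m\sqrt L)^{1/2}+2L^{-9}\int_B|u_G|=o(1).$$

Expanding $\log(1+r)$, we obtain, uniformly in $G$,

$$(5.6)\qquad2\sum_{X_i\in B}y(X_i)-2n\int_Brf_0=q(u_G)+o(1).$$

Since $\int rf_0=0$, the rest of $2\ell(G)$ equals $2\int_{B^c}y\,d\alpha_n-2K(G)$.

With probability $1-O(L^{-10})$, no observation lies outside $B^*$ and at most $4m$ lie outside $B$. By (5.5), it remains to bound $\int_Iy\,d\alpha_n$ for each component $I$ of $B^*\setminus B$. Apply Lemma 1(a) with $b=C\log L$ so large that $e^{-b}\le1/m$. Choose a representative in $\mathcal G_n$ from each class that meets $\mathcal G_n$. Bernstein's inequality and a union bound give, with probability $1-O(L^{-10})$,

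$$\Big|\int_Iy\,d\alpha_n\Big|\le C\log L\,\Big(n\int_Iy^2f_0\Big)^{1/2}+C\log^3L$$

for all representatives. Passing to another member of a class changes the left side and the square root by $O(1)$. Finally, $y^2\le3(e^y-1-y)$ for $y\ge-1$, so $n\int_Iy^2f_0\le3K(G)$. $\square$

Let $\bar Q=\max_{G\in\mathcal G_n}q(u_G)$, attained at $u^*$. Convexity of $\mathcal G_n$ gives

$$(5.7)\qquad q(u_G)\le\bar Q-\|u_G-u^*\|^2\quad(G\in\mathcal G_n).$$

Taking $G=G_0$ shows that $\|u^*\|^2\le\bar Q$. By (5.3) and (5.7), on $\Omega_n$,

$$(5.8)\qquad\|u_{\hat G}-u^*\|^2+K(\hat G)\le R_n:=\bar Q-\Lambda_n+C\log^3L.$$

The next lemma records how positivity limits the degrees of freedom.

LEMMA 3. *Let $\mu\mapsto h_\mu$ be a smooth curve of nonnegative unit vectors in $L^2(\mathbb R)$, defined on a compact interval and of arc length $l$. Let $Q_h(J)$ be the supremum of $2\int v\,dW-\int v^2$ over $v=\int_Jh_\mu\,\nu(d\mu)$ with $\nu\ge0$. Then $Q_h$ is increasing and subadditive in $J$, and for $p\ge1$,*

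$$|\nu|^2\le2(1+l)\int v^2,\qquad\{EQ_h(J)^p\}^{1/p}\le C_p(1+l),$$

$$E\sup_\mu\Big(\int h_\mu\,dW\Big)^2\le C\log(2+l).$$

*Every such $v$ satisfies $\int v\,dW\le\{Q_h(J)\int v^2\}^{1/2}$. For closed $J$, the supremum is attained at a $v$ with $\int v^2=Q_h(J)$.*

PROOF. Subadditivity holds because inner products of nonnegative functions are nonnegative. Cut the curve into at most $1+l$ arcs of length at most one. Inner products within an arc are at least $1/2$. If $\nu_i$ is the part of $\nu$ on the $i$th arc, then $\int v^2\ge\frac12\sum_i|\nu_i|^2$. This bounds $|\nu|$.

On an arc, the supremum $Z_i$ of $|\int h_\mu\,dW|$ is at most its value at an endpoint plus the integral of $|\int\partial_\mu h_\mu\,dW|$. Hence $Z_i$ has bounded sub-Gaussian norm. Since $Q_h(J)\le2\sum_iZ_i^2$, the two moment bounds follow. The last assertions follow by optimizing over multiples of $v$ and by weak compactness. $\square$

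We use two curves. The first is $g_\mu(x)=\phi(x-2\mu)^{1/2}$. It has unit speed and $\int g_sg_t=e^{-(s-t)^2/2}$. Thus we may take $S(\mu)=\int g_\mu\,dW$, and $Q_g$ is the functional (2.2).

For the second, let $e_\mu$ be the positive multiple of $\phi(\cdot-\mu)/\sqrt{f_0}$ with $\|e_\mu\|=1$, for $|\mu|\le3\sqrt L$. Write $Q_B$ for the functional of the curve $e_\mu1_B$. The *contribution* of a set $J$ to $u_G$ is $\sqrt n f_{G|_J}/\sqrt{f_0}$. It has the form $\int_Je_\mu\,\nu(d\mu)$ with $\nu\ge0$.

Put $\omega(x)=e^{-x^2/14}$, so that $\sqrt{f_0}\le C\omega$. For $\log L\le w\le L^{1/3}$, put $J_w=[x_-/2+w,\ x_+/2-w]$. We claim that the second curve has speed at most one, and that

$$(5.9)\qquad EQ_B(J_w^c)\le Cw,\qquad\langle\omega,e_\mu\rangle\le Ce^{-c\mu^2},\qquad\sup_{\mu\in J_w}\int_{B^c}e_\mu^2\le Ce^{-w^2/2}.$$

Here the complement of $J_w$ is taken in $[-3\sqrt L,3\sqrt L]$.

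To see this, write $e_\mu^2=e^{-V}$. By (5.1), $|V'(x)-x+2\mu|\le M$ and $V''\ge1$. The mode on the line is thus within $M$ of $2\mu$. Under the normalized density $e^{-V}$, either on $B$ or on the line, the distance to its mode is stochastically smaller than the absolute value of a standard normal variable. This proves the third bound. It also proves the second, since the mode on $B$ has absolute value at least $|\mu|/3-M$.

The speed of the curve is the standard deviation of the density $e_\mu^21_B$, so it is at most one. If $z=2\mu-x_+-M>0$, then $V'\le-z$ on $B$. Comparison with an exponential distribution then bounds the speed by $\sqrt2/z$. The left end is treated in the same way. The two parts of the curve outside $J_w$ therefore have length $O(w+\log L)$, and Lemma 3 gives the first bound.

LEMMA 4. *Let $Q_t=Q([0,t])$. The limits* (2.3) *exist and satisfy the stated bounds, and $(Q_t-\kappa t)/(\sigma\sqrt t)\xrightarrow{D}N(0,1)$.*

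PROOF. Let $Y$ be the squared length of the projection of a standard normal vector on a nonzero polyhedral cone. We use three known facts.

First, $Y$ is a mixture of chi-square variables (Shapiro [21]), so $\operatorname{var}Y\ge2EY$. Second, the Gaussian Poincaré inequality gives $\operatorname{var}Y\le4EY$. Third, the total variation distance from $Y$ to the normal law with the same mean and variance is at most $C(EY)^{-1/2}$, with $C$ absolute (Goldstein, Nourdin and Peccati [7]).

For finite $I$, $Q(I)$ is such a variable. Let $I$ increase to a dense subset of $[0,t]$. By monotone convergence, the three bounds hold for $Q_t$, the last in Kolmogorov distance.

The kernel in (2.2) has operator norm at most $\sqrt{2\pi}$. Taking $\nu(ds)=(2\pi)^{-1/2}S(s)_+\,ds$ gives $EQ_t\ge(8\pi)^{-1/2}t$. It remains to find the mean and variance.

Given $t_1,t_2>0$, let $t=2+t_1+t_2$ and $b=\log t$. Put $I_1=[-b-t_1,-b]$ and $I_2=[b,b+t_2]$, with maximizing measures $\nu_1,\nu_2$. Then

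$$0\le Q(I_1)+Q(I_2)-Q(I_1\cup I_2)\le2|\nu_1||\nu_2|e^{-2b^2}.$$

Let $Y_1$ be $Q(I_1)$ computed after replacing $W$ on the positive half-line by independent noise. Define $Y_2$ symmetrically, using another independent noise. Then $Y_1$ and $Y_2$ are independent.

Each replacement changes $S$, uniformly on the relevant interval, by a variable with $L^4$ norm at most $Cte^{-cb^2}$. The maximizing masses have $L^4$ norm at most $Ct$, by Lemma 3. Hence $Q(I_1\cup I_2)-Y_1-Y_2$ is bounded in $L^2$.

Filling the gap $[-b,b]$ and then removing length $2b$ at one end changes $Q$ by $O(b)$ in $L^2$. Thus a copy of $Q_{t_1+t_2}$ is within $C\log t$ of $Y_1+Y_2$ in $L^2$. It follows that

$$|F(t_1+t_2)-F(t_1)-F(t_2)|\le Ct^\gamma$$

holds for $F(z)=EQ_z$ with $\gamma=1/4$, and for $F(z)=\operatorname{var}Q_z$ with $\gamma=3/4$.

Now use the argument of Hyers [10]. By telescoping, $\lim_j2^{-j}F(2^jz)$ exists and differs from $F(z)$ by $O\{(1+z)^\gamma\}$. The limit is additive and nonnegative, hence linear. Therefore $EQ_t=\kappa t+O(t^{1/4})$ and $\operatorname{var}Q_t=\sigma^2t+O(t^{3/4})$. $\square$

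The next inequality controls the mass near the true atoms. It is a form of the strong identifiability of Chen [3].

LEMMA 5. *Assume* (ii) *and let $A=M+1$. For every subprobability measure $\Gamma$ and every $\psi\in C^2[-A,A]$,*

$$\Big|\int_{[-A,A]}\psi\,d(\Gamma-G_0)\Big|\le C\|\psi\|_{C^2}\,\delta(\Gamma),\qquad\delta(\Gamma)=\int|f_\Gamma-f_0|.$$

PROOF. The Fourier transform of $\Gamma-G_0$ is bounded at $t$ by $e^{t^2/2}\delta(\Gamma)$. Thus $|\int p\,d(\Gamma-G_0)|\le C_p\delta(\Gamma)$ whenever $p$ is the Fourier transform of a finite complex measure with bounded support. One such function is

$$p_0(\mu)=\prod_{j=1}^s\Big\{1-\frac{\sin(\mu-\theta_j)}{\mu-\theta_j}\Big\},$$

which is comparable to $\min\{1,\min_j(\mu-\theta_j)^2\}$. Hence $\int p_0\,d\Gamma\le C\delta(\Gamma)$.

By Hermite interpolation, choose fixed trigonometric polynomials $a_j,b_j$ such that $p=\sum_j\{\psi(\theta_j)a_j+\psi'(\theta_j)b_j\}$ matches $\psi$ and $\psi'$ at every $\theta_j$. Then $|\psi1_{[-A,A]}-p|\le C\|\psi\|_{C^2}\,p_0$ on the line. Integrating $p$ and this difference separately proves the lemma. $\square$

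PROOF OF THEOREM 1. Assume (ii) with $s\le k$. Take $w=\log^2L$, so that $e^{-cw}$ is smaller than every power of $1/L$. Put $J=\{\mu\in J_w:|\mu|\ge w\}$.

*Step* 1: *upper bound.* For $G\in\mathcal G_n$, write $u_G=u_0+u_1+u_2+u_3$, where

$$u_0=\sqrt n\,(f_{G|_{[-A,A]}}-f_0)/\sqrt{f_0},$$

and $u_1,u_2,u_3$ are the contributions of $\{A<|\mu|<w\}$, $J$ and $J_w^c$.

Apply Lemma 5 to $\psi(\mu)=\phi(x-\mu)/\sqrt{f_0(x)}$, whose $C^2$ norm is at most $C\omega(x)$. Apply it also to the integral of this function against $W$ over $B$. That process and its first three derivatives have bounded variances, so its $C^2$ norm is $O_P(1)$. For any subprobability $\Gamma$ agreeing with $G$ on $[-A,A]$, we obtain

$$(5.10)\qquad|u_0|\le C\sqrt n\,\delta(\Gamma)\,\omega,\qquad|\langle W,u_0\rangle|\le O_P(1)\sqrt n\,\delta(\Gamma),$$

where the $O_P(1)$ factor does not depend on $G$.

First take $\Gamma=G$. Then $|u_0|\le CL^{3/2}\omega$. Since $0\le u_2+u_3\le u_G-u_0$, Lemma 3 shows that the measure representing $u_2+u_3$ has mass at most $CL^2$. By (5.9), $\langle u_0,u_2+u_3\rangle=o(1)$. The cross products among $u_1,u_2,u_3$ are nonnegative, so

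$$q(u_G)\le q(u_0+u_1)+q(u_2)+q(u_3)+o(1).$$

Next take $\Gamma=G|_{(-w,w)}$ and put $z=\|u_0+u_1\|$. The Cauchy–Schwarz inequality on $B$ and Lemma 2(a) on $B^c$ give $\sqrt n\,\delta(\Gamma)\le z+1$. By (5.10), $\|u_0\|$ and $\|u_1\|$ are at most $C(z+1)$. Since $Q_B([-w,w])=O_P(w)$,

$$q(u_0+u_1)\le O_P(\sqrt w)(z+1)-z^2\le O_P(w).$$

Also $q(u_3)\le Q_B(J_w^c)=O_P(w)$. Thus, uniformly in $G\in\mathcal G_n$,

$$(5.11)\qquad q(u_G)\le q(u_2)+O_P(w)\le Q_B(J)+O_P(w).$$

*Step* 2: *lower bound.* Let $v=\int_Je_\mu\,d\nu$ attain $Q_B(J)$. By Lemma 3, both $\|v\|^2$ and $|\nu|$ are $O_P(\sqrt L)$. Write $v=\sqrt nf_\Gamma/\sqrt{f_0}$, with $\Gamma\ge0$ on $J$. Since $\int_B\phi(x-\mu)\,dx\ge1/2$ on $J$, (5.9) gives

$$\sqrt n\,|\Gamma|\le2\langle\sqrt{f_0},v\rangle\le C|\nu|e^{-cw^2}.$$

Put $G^\circ=(1-|\Gamma|)G_0+\Gamma$, so that $u_{G^\circ}=v-\sqrt n\,|\Gamma|\sqrt{f_0}$. By (5.9), $\int_{B^c}u_{G^\circ}^2=o_P(1)$. Hence $G^\circ\in\mathcal G_n$ with probability tending to one, and $K(G^\circ)=o_P(1)$. Both $q(u_{G^\circ})$ and $\|u_{G^\circ}\|^2$ equal $Q_B(J)+o_P(1)$. From (5.3), (5.7), (5.8) and (5.11),

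$$(5.12)\qquad\Lambda_n=Q_B(J)+O_P(\log^3L),\quad R_n=O_P(\log^3L),\quad\|u^*-u_{G^\circ}\|^2=O_P(w).$$

*Step* 3: *the leading term is free of $G_0$.* For positive $\mu\in J$, put $t(\mu)=\mu-\theta_s/2$ and

$$\rho(x)=1_B(x)\{\pi_s\phi(x-\theta_s)/f_0(x)\}^{1/2}.$$

Then $e_\mu1_B=\rho g_{t(\mu)}/\|\rho g_{t(\mu)}\|$. We have $0\le\rho\le1$, and $1-\rho\le Ce^{-cw}$ within distance $w/2$ of $2t(\mu)$. Hence $(1-\rho)g_t$ and $(1-\rho)\partial_tg_t$ have $L^2(\mathbb R)$ norms $O(e^{-cw})$ at $t=t(\mu)$. For negative $\mu$, use $\theta_1$ and $\pi_1$ in the same way. Bounding a supremum by an endpoint value and the integral of the derivative gives

$$\sup_{\mu\in J}|\langle W,e_\mu\rangle-S(t(\mu))|=O_P(Le^{-cw}).$$

The two covariance kernels differ uniformly by $O(e^{-cw})$. The maximizing measures of both problems have mass $O_P(\sqrt L)$. Therefore $Q_B(J)=Q(t(J))+o_P(1)$.

The set $t(J)$ is obtained from $I_n=[-\sqrt{L/2},\sqrt{L/2}]$ by deleting three intervals of length $O(w)$. Subadditivity and (5.12) give

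$$\Lambda_n=Q(I_n)+O_P(\log^3L).$$

The length of $I_n$ is $\sqrt{2L}$, and $\log^3L=o(L^{1/4})$. Lemma 4 now proves the assertion for $\Lambda_n$.

*Step* 4: *the null fit.* Under $H_0$, $\ell(\hat G_k)\ge0$, so $\hat G_k\in\mathcal G_n$ on $\Omega_n$. Its component $u_2$ is a sum of at most $k$ nonnegative multiples of the $e_\mu$. By Lemma 3,

$$q(u_2)\le k\sup_\mu\langle W,e_\mu\rangle^2=O_P(\log L).$$

Then (5.3) and (5.11) give $\ell(\hat G_k)=O_P(\log^3L)$. Thus $T_k$ has the same limit as $\Lambda_n$.

Finally, suppose that $H_0$ fails. Hellinger convergence of $f_G$ to $f_0$ implies weak convergence of $G$ to $G_0$, by characteristic functions. A weak limit of distributions on at most $k$ points is again of that form. Hence $\mathcal G_n$ contains no such distribution for large $n$. On the event of Lemma 1(b), $\ell(\hat G_k)<-L$, and so $T_k\ge2L$. $\square$

For Theorems 2 and 3, put $\eta=(\log L)^{-1/2}$. Let $N$ be the smallest even integer above $(1+\eta)d_n$, and let $N_-=\lfloor(1-\eta)d_n\rfloor$. Stirling's formula gives

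$$(5.13)\qquad\log N!=\{1+\eta+o(\eta)\}L,\qquad\log N_-!=\{1-\eta+o(\eta)\}L.$$

Note that $d_n=o(\eta L)$. Comparing mixtures through Hermite polynomials and moments is standard; see Wu and Yang [22]. In the next lemma, one even moment separates a polynomial part of $u_G$ from a nonnegative remainder.

LEMMA 6. *Let $a=\sqrt N$. For $G\in\mathcal G_n$, put $u_1=\sqrt n(f_{G|_{[-a,a]}}-f_0)/\sqrt{f_0}$.*

(a) *Uniformly in $G$, $\|u_1\|\le e^{C\sqrt L}$, and $|u_1|\le n^{o(1)}\omega$ on the line.*

(b) *We have $\bar Q\le Y_n+\epsilon_n$, where $Y_n$ is chi-square with $\{1+o(1)\}d_n$ degrees of freedom and $E\epsilon_n^2\to0$.*

PROOF. Let $\beta_j(\Gamma)$ be the $j$th moment of $\Gamma$, and let $\mathrm{He}_j$ be the monic Hermite polynomials for $\phi$. Then

$$\beta_j(G)-\beta_j(G_0)=\int\mathrm{He}_j\,(f_G-f_0).$$

Let $j\le N$. By (5.2) and the Cauchy–Schwarz inequality, the integral over $B$ is at most $e^{C\sqrt L}(j!/n)^{1/2}$ in absolute value.

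On $B^c$, use $|\mathrm{He}_j(x)|\le(x^2+j)^{j/2}$. Apply Lemma 2(a) for $|x|\le7\sqrt L$, and the bound $f_G,f_0\le\phi(|x|-3\sqrt L)$ beyond that. The integral over $B^c$ is then at most $C(50L)^{j/2}m/n$. This is less than $(j!/n)^{1/2}$, because $(50L)^j/j!\le(50eL/N)^N=n^{o(1)}$.

By (5.13), $M^N\le(N!/n)^{1/2}$. We conclude that

$$|\beta_j(G)-\beta_j(G_0)|\le e^{C\sqrt L}(j!/n)^{1/2}\quad(j\le N),\qquad\beta_N(G)+\beta_N(G_0)\le e^{C\sqrt L}(N!/n)^{1/2}.$$

Let $\varrho=(\phi/f_0)^{1/2}$ and $h_j=\mathrm{He}_j\,(\phi/j!)^{1/2}$. The $h_j$ are orthonormal on the line, and

$$u_1=\varrho\sum_{j\ge0}c_jh_j,\qquad c_j=(n/j!)^{1/2}\{\beta_j(G|_{[-a,a]})-\beta_j(G_0)\}.$$

The inequality $|\mu|^j\le a^{j-N}\mu^N$ holds for $|\mu|>a$ when $j\le N$, and for $|\mu|\le a$ when $j>N$. Since $N!\le j!\,N^{N-j}$ for $j\le N$, we obtain

$$(5.14)\qquad c_j^2\le e^{C\sqrt L}\prod_{N<i\le j}\frac Ni\qquad(j\ge0),$$

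where an empty product is one. This and (5.2) bound $\|u_1\|$. They also give $\sum_j2^jc_j^2\le e^{CN}=n^{o(1)}$. Mehler's formula states that

$$\sum_{j\ge0}2^{-j}\,\mathrm{He}_j(x)^2/j!=(4/3)^{1/2}e^{x^2/3}.$$

The Cauchy–Schwarz inequality now gives $u_1(x)^2\le n^{o(1)}e^{-x^2/6+C|x|}$. This proves (a).

For (b), we construct a fixed subspace $V_+\subset L^2(B)$ of dimension $\{1+o(1)\}d_n$, and fixed functions $z_i$ with $\sum_i\|z_i\|\le L^{-2}$, with the following property. On $B$, each $u_G$ is an element of $V_+$ plus a series $\sum_i\gamma_iz_i$ with $|\gamma_i|\le1$. Since $\|u_G\|^2\le5L^3$, this will give

$$\bar Q\le\|\Pi_+W\|^2+2\sum_i|\langle W,z_i\rangle|+o(1),$$

where $\Pi_+$ is the projection on $V_+$. That inequality proves (b).

For $u_1$, include in $V_+$ the functions $\varrho h_j$ with $j\le N_1=N+\lceil L^{7/8}\rceil$. At $j=N_1$, the product in (5.14) is at most $\exp\{-(N_1-N)^2/(2N_1)\}\le\exp(-L^{3/4})$. Its later factors are at most $1-cL^{-1/8}$. The bounds on the norms of the omitted terms therefore sum to $o(L^{-2})$.

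The remainder is $u_G-u_1=\varrho v$, where $v$ is a nonnegative mixture of the $g_\mu$ with $|\mu|\le3\sqrt L$. By (a) and (5.2), $\|v\|\le e^{C\sqrt L}$. Unless $v=0$, we have $|(\log v)'|\le5\sqrt L$ for $|x|\le4\sqrt L$. For those $x$ and all real $z$, it follows that

$$v(x)\le\exp[C\sqrt L\{1+\operatorname{dist}(x,B)\}],\qquad|v(x+iz)|\le e^{z^2/4}v(x).$$

The second inequality uses positivity of the mixture.

Cut $B$ into $O(L^{1/4})$ intervals with lengths between $L^{1/4}$ and $2L^{1/4}$. On the complex disc of radius $2L^{1/4}$ about a midpoint, $|v|\le e^{C\sqrt L}$. There are at most four exceptions, near the ends of $B$, and for them $|v|\le e^{CL^{3/4}}$. By Cauchy's estimate, the $j$th Taylor term is bounded on its interval by $2^{-j}$ times the bound on the disc.

Include in $V_+$ the products of $\varrho$ with polynomials of degree at most $C'\sqrt L$ on each ordinary interval, and at most $C'L^{3/4}$ on each exceptional one. For large $C'$, the bounds on the omitted terms sum to $o(L^{-2})$. This adds $O(L^{3/4})=o(d_n)$ dimensions. $\square$

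LEMMA 7. *Uniformly over $\mathcal P_M$, $\Lambda_n=\bar Q+O_P(L^{1/3})$.*

PROOF. The upper bound follows from (5.8). For the lower bound, let $G$ attain $\bar Q$. By Lemma 6, we may assume that $\|u_G\|^2\le\bar Q\le L^2$.

Take $w=L^{1/3}$. Write $u_G=u_1+u_2+u_3$, with $u_1$ as in Lemma 6, and with $u_2,u_3$ the contributions of $J_w\setminus[-a,a]$ and $J_w^c$. By Lemmas 3 and 6(a), the measure representing $u_2+u_3$ has mass at most $e^{C\sqrt L}$. Since $|\mu|\ge\sqrt L/2$ outside $J_w$, (5.9) gives $\langle\omega,u_3\rangle\le n^{-c}$. Hence, with a smaller $c$,

$$\langle u_1+u_2,u_3\rangle\ge-n^{-c},\qquad\gamma:=\sqrt n\,G(J_w^c)\le\langle\sqrt{f_0},u_3\rangle+Cm/\sqrt n\le n^{-c}.$$

Let $G'=G|_{J_w}+G(J_w^c)G_0$. Then $u_{G'}=u_1+u_2+\gamma\sqrt{f_0}$, and the last display gives

$$\|u_{G'}\|^2\le L^2+o(1),\qquad\bar Q\le q(u_{G'})+Q_B(J_w^c)+o_P(1).$$

Lemma 6(a) and (5.9) give $\int_{B^c}u_{G'}^2=o(1)$, because $w^2/\sqrt L\to\infty$. So $G'\in\mathcal G_n$ and $K(G')=o(1)$. Now apply (5.3) to $\Lambda_n\ge2\ell(G')$, and use $Q_B(J_w^c)=O_P(w)$. $\square$

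The lower bounds use polynomial perturbations of $G_0$, in the spirit of [15, 20].

LEMMA 8. *Assume* (iii). *There are orthonormal functions $s_1,\ldots,s_{N_-}$ in $L^2(\mathbb R)$ and an affine family $\{G_\vartheta:\vartheta\in\mathbb R^{N_-},\ |\vartheta|\le L\}\subset\mathcal P_M\cap\mathcal G_n$ such that*

$$u_{G_\vartheta}=\sum_j\vartheta_js_j,\qquad\sup_x|f_{G_\vartheta}(x)/f_0(x)-1|\le e^{-\sqrt L}.$$

PROOF. Consider the $N_-$-dimensional space of polynomials $p$ on $I_0$ with degree at most $N_-$ and integral zero. Identify $p$ with the measure $p(\mu)\,d\mu$. Expansion in Legendre polynomials, whose coefficients grow at most geometrically, gives

$$\sup|p|\le C^{N_-}\max_{j\le N_-}|\beta_j(p)|.$$

The identity $\mathrm{He}_j(x+\mu)=\sum_i\binom ji\mu^{j-i}\mathrm{He}_i(x)$ gives $\int\mathrm{He}_j^2f_0\le(1+M)^{2j}j!$. Since $\beta_j(p)=\int\mathrm{He}_jf_p$, the Cauchy–Schwarz inequality and (5.13) yield

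$$\sup|p|\le e^{-\eta L/3}\Big(n\int f_p^2/f_0\Big)^{1/2}.$$

Choose a basis $p_j$ for which the functions $s_j=\sqrt nf_{p_j}/\sqrt{f_0}$ are orthonormal. Set $G_\vartheta=G_0+\sum_j\vartheta_jp_j$. For $|\vartheta|\le L$, condition (iii) gives $(1-e^{-\sqrt L})G_0\le G_\vartheta\le(1+e^{-\sqrt L})G_0$. Also $nH^2(f_{G_\vartheta},f_0)\le|\vartheta|^2$. The assertions follow. $\square$

PROOF OF THEOREM 2. Part (a) follows from Lemmas 6(b) and 7.

For (b), let $V_-$ be the span of the $s_j1_B$, with projection $\Pi_-$. Lemma 8 gives $\int_{B^c}s_j^2\le2me^{-2\sqrt L}$. Hence $V_-$ has dimension $N_-$, and each of its elements of norm at most $L/2$ equals some $u_{G_\vartheta}$ on $B$.

The variable $Y=\|\Pi_-W\|^2$ is chi-square with $N_-$ degrees of freedom. When $Y\le L^2/4$, (5.7) gives $\|u^*-\Pi_-W\|^2\le\bar Q-Y$. The complementary event has probability at most $e^{-cL^2}$, and $\|u^*\|^2\le5L^3$. By Lemma 6(b),

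$$(5.15)\qquad E\|u^*-\Pi_-W\|^2\le E\bar Q-N_-+o(1)\le o(d_n).$$

In particular, $df_n:=E\bar Q=\{1+o(1)\}d_n$.

As a functional of $W$, $\bar Q-Y$ has gradient $2(u^*-\Pi_-W)$. The Gaussian Poincaré inequality and (5.15) give $\operatorname{var}(\bar Q-Y)=o(d_n)$. Since $L^{1/3}=o(\sqrt{d_n})$, Lemma 7 yields

$$\Lambda_n-df_n=Y-N_-+o_P(\sqrt{d_n}).$$

The central limit theorem for $Y$ completes the proof. $\square$

PROOF OF THEOREM 3. By Lemma 2(a), (5.8) and $\|u^*\|^2\le\bar Q$, on $\Omega_n$,

$$(5.16)\qquad\big|n\mathcal L(f_0,f_{\hat G})-\|u^*\|^2\big|\le C\{(\bar QR_n)^{1/2}+R_n\}+o(1).$$

Under (ii), part (b) follows from (5.12) and Theorem 1. Under (iii), it follows from (5.15), Lemma 7 and Theorem 2.

We next prove the upper bound in (a). On $\Omega_n$, $0\le R_n\le\bar Q+C\log^3L$. Lemma 6 gives $E\bar Q^2\le Cd_n^2$, and Lemma 7 gives $R_n=o_P(d_n)$ uniformly. Hence $E(R_n1_{\Omega_n})=o(d_n)$ uniformly. By (5.16),

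$$E\{n\mathcal L(f_0,f_{\hat G})1_{\Omega_n}\}\le E\bar Q+o(d_n)\le\{1+o(1)\}d_n.$$

On $\Omega_n^c\cap\{\hat G\in\mathcal G_n\}$, Lemma 2(a) bounds $n\mathcal L$ by $CL^3$. This event contributes $O(L^{-6})$. On every sample, joint convexity of $D$ gives

$$H^2(f_0,f_{\hat G})\le D(f_0,f_{\hat G})\le(M+\max|X_i|)^2/2.$$

By Lemma 1(b) and the Cauchy–Schwarz inequality, the event $\{\hat G\notin\mathcal G_n\}$ contributes $O(Ln^{-1/2})$. This proves the upper bound.

For the lower bound, apply Lemma 8 with $G_0$ uniform on $[-M,M]$. Give the $\vartheta_j$ independent priors with density $L^{-1/2}\cos^2\{\pi t/(2\sqrt L)\}$ on $[-\sqrt L,\sqrt L]$. Then $|\vartheta|\le L$. Each prior has Fisher information $\pi^2/L$, and the sample information for $\vartheta_j$ is

$$\int s_j^2f_0/f_{G_\vartheta}\le1+o(1).$$

The van Trees inequality (Gill and Levit [6]) bounds the Bayes mean squared error below by the reciprocal of the sum of the prior information and the average sample information. Apply it to each coordinate, conditionally on the others. For every estimator $\tilde\vartheta$,

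$$(5.17)\qquad E|\tilde\vartheta-\vartheta|^2\ge\{1-o(1)\}N_-.$$

For Kullback–Leibler loss, the Bayes estimator is the posterior mean density. Since the family is affine, it equals $f_{G_{\tilde\vartheta}}$, where $\tilde\vartheta$ is the posterior mean. The uniform bound in Lemma 8 gives

$$2nD(f_{G_\vartheta},f_{G_{\tilde\vartheta}})=\{1+o(1)\}|\tilde\vartheta-\vartheta|^2.$$

For Hellinger loss, the same bound shows that $2\sqrt n(\sqrt{f_{G_\vartheta}}-\sqrt{f_0})$ is within $o(1)$ of $\sum_j\vartheta_js_j$ in $L^2(\mathbb R)$. Given any $\tilde f$, set $\tilde\vartheta_j=2\sqrt n\int(\tilde f^{1/2}-f_0^{1/2})s_j$. Bessel's inequality gives

$$|\tilde\vartheta-\vartheta|\le2\sqrt n\,H(f_{G_\vartheta},\tilde f)+o(1).$$

For either loss, (5.17) shows that the minimax risk is at least $\{1-o(1)\}d_n/n$. This matches the upper bound for the NPMLE. $\square$
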